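\documentclass[10pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\caB}{\mathcal B}
\newcommand{\caH}{\mathcal H}
\newcommand{\caK}{\mathcal K}
\newcommand{\caL}{\mathcal L}
\newcommand{\caP}{\mathcal P}
\newcommand{\caU}{\mathcal U}
\newcommand{\ch}[1]{{}^\vee\!#1}
\newcommand{\LG}{{}^L\!G}
\newcommand{\LH}{{}^L\!H}
\newcommand{\wt}{\widetilde}
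\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\iNT}{int}

\begin{document}
\title{Hermitian forms and Langlands functoriality\\ for real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Does Langlands functoriality preserve unitarity?

To make the question precise, let $G$ be a connected reductive group over $\R$. The irreducible representations of its pure inner forms are parametrized by pairs $(\phi,\tau)$. Here $\phi\colon W_\R\to\LG$ is an L-parameter, and $\tau$ is a character of the component group $A_\phi$ of its centralizer. Write $J_G(\phi,\tau)$ for the representation. Now take a second group $H$ and an L-homomorphism
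$$
\iota\colon \ch H\rtimes W_\R\to\LG .
$$
We always assume that $\iota$ has finite kernel on $\ch H$ and is trivial on $\R_{>0}\subset W_\R$. A parameter $\phi$ for $H$ gives a parameter $\iota\phi$ for $G$, and a map $A_\phi\to A_{\iota\phi}$. So each member $J_G(\iota\phi,\tau)$ of the new L-packet comes from a definite representation $J_H(\phi,\tau\circ\iota)$. If the latter is unitary, is the former?

For $GL(n,\R)$, Adams and Vogan showed that a representation is Hermitian exactly when its parameter is \cite[Theorem 1.5]{av}. They pointed out that for other groups one should use an antiholomorphic involution of $\LG$, and postponed the matter. Unitarity requires more than the existence of a Hermitian form: one has to find its signature on the dual side.

Some hypothesis is needed. Take $H=PGL(2)$, $G=SO(5)$, and let $\iota$ be the symmetric cube. The parameter $|\cdot|^a\oplus|\cdot|^{-a}$ gives a unitary representation of $PGL(2,\R)$ for $0\le a\le\frac12$. Its transfer to $SO(3,2)$ is unitary for $a\le\frac16$, but not for $\frac16<a<\frac14$ \cite{barbasch}. What happens at $a=\frac16$ is that a pole of the symmetric sixth power L-factor reaches $s=1$. We show that poles of this kind are the only obstruction.

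Let $r$ be the representation of $\ch H\rtimes W_\R$ on $\ch\g/\ch\h$.

\begin{theorem}
\label{t:main}
Assume that $H(\R)$ and $G(\R)$ have compact Cartan subgroups. Let $\phi$ be a parameter for $H$ with real infinitesimal character, and assume
\begin{equation}
\label{e:nopole}
L(s,r\circ\phi)\text{ has no pole with }s\ge1 .
\end{equation}
If $J_H(\phi,\tau\circ\iota)$ is unitary, then so is $J_G(\iota\phi,\tau)$.
\end{theorem}

The group $H$ need not be endoscopic, nor have the same rank as $G$. The representation need not be generic, spherical, or of Arthur type, and its infinitesimal character may be singular and nonintegral.

In fact the whole signature transfers. Put
$$
\iota_*J_H(\phi,\tau)=\bigoplus_{\tau'\circ\iota=\tau}J_G(\iota\phi,\tau').
$$
The signature of an invariant Hermitian form is a pair $(P,N)$ of representations of $K$. By \cite{v84}, $P$ and $N$ are, in a unique way, combinations of restrictions of irreducible tempered representations with real infinitesimal character. Applying $\iota_*$ to these tempered representations defines a linear map $\iota_K$ on such combinations.

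\begin{theorem}
\label{t:signature}
Keep the assumptions on $H$, $G$ and $\phi$. If a nonzero invariant Hermitian form on $\pi=J_H(\phi,\tau)$ has signature $(P,N)$, then $\iota_*\pi$ has a nondegenerate invariant Hermitian form of signature $(\iota_KP,\iota_KN)$.
\end{theorem}

Theorem \ref{t:main} is the case $N=0$.

The closest earlier result is Vogan's theorem that cohomological induction from a $\theta$-stable parabolic $\mathfrak l+\fu$ preserves unitarity in the weakly good range \cite{v84}. There the infinitesimal character is required to be $\ge0$ on the coroots of $\fu$. For this $\iota$, condition \eqref{e:nopole} holds as soon as it is $>-1$ (Corollary \ref{c:levi}). Barbasch, Ciubotaru and Pantano use petite $K$-types to compare a nonspherical principal series with a spherical one for the group of good roots, and obtain necessary conditions for unitarity \cite{bcp}. Theorem \ref{t:main} gives a sufficient condition, which applies to split $F_4$ and $E_8$ (Corollary \ref{c:good}). The unitarity of Arthur packets was recently proved by Adams, Ionov, Mason-Brown and Vogan \cite{aimv}. We neither use nor recover that theorem.

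\medskip

The idea of the proof is as follows.

Adams, van Leeuwen, Trapa and Vogan \cite{altv}, following \cite{v84} and Yee's work on highest weight modules \cite{yee}, compute signatures by deforming a parameter to a tempered one. (For the Hodge theory behind this see \cite{dv}.) Their algorithm uses the Kazhdan--Lusztig--Vogan polynomials, which behave well under $\iota$ when \eqref{e:nopole} holds. It also uses three kinds of signs:
\begin{enumerate}
\item the substitution $q\mapsto -q$ in the polynomials,
\item orientation numbers,
\item the action of the Cartan involution on lowest $K$-types.
\end{enumerate}
The second and third are not preserved by $\iota$, so the algorithms for $H$ and $G$ do not match term by term.

We therefore move all three signs to the dual side. The orientation number counts the poles of the adjoint L-factor in the interval $(0,1)$. The sign in (3) is an explicit power of $i$, additive in the adjoint representation, times a character value of $A_\phi$. The substitution in (1), combined with these character values, is the action of complex conjugation on the intersection cohomology of the space of parameters (Theorem \ref{t:conj}). This last point takes most of the work. The outcome is that an invariant Hermitian form on $J(\phi,\tau)$ amounts to an extension of $\tau$ to the antiholomorphic symmetries of $\phi$, and that signatures are computed by Lefschetz numbers (Theorem \ref{t:forms}). That description is functorial.

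Our results stop short of the general case in two ways. For groups without a compact Cartan subgroup, such as complex groups, \cite{altv} needs twisted polynomials, and we do not treat these. We also make the usual restriction to real infinitesimal character.

\section{L-parameters}
\label{s:parameters}

From now on $G$ is a connected complex reductive group, taken in the inner class of its compact form. Fix Cartan and Borel subgroups $T\subset B$. Let $\rho$ and $\ch\rho$ be the half sums of the positive roots and coroots of $G$.

A {\em pure real form} is a conjugacy class of elements $x\in G$ with $x^2=\exp(2\pi i\ch\rho)$. Its Cartan involution is $\iNT(x)$. We put $K=\Cent_G(x)$, and a representation means a $(\g,K)$-module. Note that $x$ is central in $K$. If the center of $G$ is connected, every real form in the inner class arises this way.

Our assumption on the inner class says that some element of $\LG\setminus\ch G$ inverts a Cartan subgroup of $\ch G$. The square of any such element is $\exp(2\pi i\rho)$. See \cite[Sections 5 and 6]{av}.

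Write $W_\R=\langle\C^*,j\rangle$, with norm $|z|=z\overline z$, $|j|=1$. A parameter $\phi$ is given by a pair $(y,\lambda)$, where
\begin{equation}
\label{e:phi}
\phi(z)=z^\lambda\overline z^{\,y\lambda},\qquad y=\exp(\pi i\lambda)\phi(j),\qquad y^2=\exp(2\pi i\lambda).
\end{equation}
Here $y\lambda$ means $\Ad(y)\lambda$. {\em All parameters have real infinitesimal character}: $\lambda$ is conjugate to an element of $X_*(\ch T)\otimes\R$. Put
$$
\lambda_0=\tfrac12(\lambda-y\lambda),\qquad \nu=\tfrac12(\lambda+y\lambda).
$$
Then $\phi(w)=\phi_0(w)|w|^\nu$ with $\phi_0$ tempered. For $t\ge0$ define $\phi_t(w)=\phi_0(w)|w|^{t\nu}$. Fix an $\LG$-invariant symmetric form on $\ch\g$, positive on $X_*(\ch T)\otimes\R$. We have $\|\lambda\|^2=\|\lambda_0\|^2+\|\nu\|^2$.

The group $A_\phi$ is an elementary abelian $2$-group. It embeds in $A_{\phi_0}$, because the centralizer of $\nu$ in a connected reductive group is connected.

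Let $I(\phi,\tau)$ be the standard module with Langlands quotient $J(\phi,\tau)$. We use the parametrization of \cite{shelstad}, \cite{abv}. Its normalization is recalled in Section \ref{s:lkt}. We need two facts about restriction to $K$.

\begin{proposition}[\cite{green}, \cite{shelstad}, \cite{aa}]
\label{p:K}
\hfil
\begin{enumerate}
\item[(a)] If $\phi$ is tempered then $J(\phi,\tau)$ has a single lowest $K$-type, of multiplicity one. The restrictions to $K$ of these representations are linearly independent.
\item[(b)] For any $\phi$, $I(\phi,\tau)|_K$ is the sum of the $J(\phi_0,\tau_0)|_K$, over the extensions $\tau_0$ of $\tau$ to $A_{\phi_0}$. The lowest $K$-types of the summands are the lowest $K$-types of $J(\phi,\tau)$.
\end{enumerate}
\end{proposition}

Let $\caK(G)$ be the complex span of the $K$-characters in (a), for all pure real forms together.

\medskip

Next we recall the geometry of \cite[Chapters 6 and 7]{abv}. Let $\mathfrak n(\lambda)\subset\ch\g$ be the sum of the eigenspaces of $\lambda$ with positive integer eigenvalue. The {\em flat} through $\lambda$ is $\Lambda=\lambda+\mathfrak n(\lambda)$. The map $\phi\mapsto(y,\Lambda)$ is a bijection on conjugacy classes. Put
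\begin{equation}
\label{e:P}
\ch E=\Cent_{\ch G}(y^2)^0,\qquad \ch K=\Cent_{\ch E}(y),\qquad \caP=\ch E\cdot\Lambda .
\end{equation}
Then $\caP$ is a partial flag variety of $\ch E$. The symmetric subgroup $\ch K$ has finitely many orbits on it, and they correspond to distinct classes of parameters. The stabilizer of $\Lambda$ has component group $A_\phi$. We write $d(\phi)$ for the codimension of its orbit.

A pair $\xi=(\psi,\tau')$ belonging to $\caP$ is thus an equivariant local system on an orbit. Let $\IC(\xi)$ be its intersection cohomology complex, placed in degree $0$ on that orbit. Its cohomology sheaves vanish in odd degrees \cite{lv}. For $\gamma=(\phi,\tau)$ define
\begin{equation}
\label{e:Q}
Q_{\xi,\gamma}(q)=\sum_k\dim\Hom_{A_\phi}\bigl(\tau,\caH^{2k}\IC(\xi)_\Lambda\bigr)\,q^k .
\end{equation}

\begin{proposition}[\cite{ic4}, {\cite[Chapter 16]{abv}}, \cite{bb}]
\label{p:KL}
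The composition factors of $I(\gamma)$ are among the $J(\xi)$, with $\xi=(\psi,\tau')$ belonging to $\caP$. The coefficient of $q^k$ in $Q_{\xi,\gamma}$ is the multiplicity of $J(\xi)$ in level $d(\phi)-d(\psi)-2k$ of the Jantzen filtration.
\end{proposition}

If $J(\xi)$ occurs and $\xi\ne\gamma$, then $\|\lambda_0\|$ is strictly larger for $\psi$ than for $\phi$ \cite[Section 6.6]{green}.

\section{L-factors}
\label{s:lfactors}

Let $V$ be a self-dual semisimple representation of $W_\R$. Define operators $y,\lambda,\lambda_0$ on $V$ as in Section \ref{s:parameters}, and assume $\lambda$ has real eigenvalues. Write $V_{\ge a}$ for the sum of the eigenspaces of $\lambda$ with eigenvalue at least $a$.

\begin{lemma}
\label{l:pole}
The poles of $L(s,V)$ are real, and the order of the pole at $s=a$ is
$$
\dim\{v\in V_{\ge a}\mid yv=e^{\pi ia}v\}.
$$
\end{lemma}

\begin{proof}
Since $V\simeq V^*$, it is enough to show that for irreducible $U$ this dimension is the order of the pole of $L(s,U^*)$. If $U=\sgn^\delta|\cdot|^{a'}$ with $\delta=0,1$, then $y$ acts by $e^{\pi i(a'-\delta)}$ and $L(s,U^*)=\Gamma_\R(s-a'+\delta)$. Both numbers are $1$ if $a'-\delta-a\in2\Z_{\ge0}$, and $0$ otherwise. If $U$ has dimension two, $\lambda$ has eigenvalues $a'<a''$, and $y$ interchanges the eigenlines. Then $L(s,U^*)=\Gamma_\C(s-a')$. Both numbers are $1$ if $a'-a\in\Z_{\ge0}$, and $0$ otherwise.
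\end{proof}

\begin{definition}
\label{d:eob}
Let $o(V)$ be the number of poles of $L(s,V)$ in $(0,1)$, with multiplicity. Put
$$
e(V)=\tfrac12\sum|a_0|-\tfrac14\tr(j\,|\,V),\qquad b(V)=e(V)+o(V),
$$
where $a_0$ runs over the eigenvalues of $\lambda_0$. For a parameter $\phi$, write $o(\phi)$, $e(\phi)$, $b(\phi)$ for the values on $\Ad\circ\phi$.
\end{definition}

These are additive in $V$, and $e(\phi_t)$ does not depend on $t$.

\begin{lemma}
\label{l:orientation}
The orientation number of $(\phi,\tau)$ is $o(\phi)$.
\end{lemma}

\begin{proof}
Choose a $y$-stable Cartan subgroup of $\ch G$ containing $\phi(\C^*)$. In terms of its roots, the orientation number of \cite[Section 20]{altv} counts two things. The first is the pairs $\{\alpha,y\alpha\}$, $y\alpha\ne\pm\alpha$, on which $\lambda$ is positive and nonintegral. The second is the roots $\alpha=y\alpha$ with $\alpha(\lambda)$ positive and nonintegral, for which $(-1)^{\lfloor\alpha(\lambda)\rfloor}$ equals the sign appearing in the parity condition. That sign is the eigenvalue of $\phi(j)$ on the root space. By Lemma \ref{l:pole}, each of these accounts for one pole in $(0,1)$, and nothing else does.
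\end{proof}

\begin{lemma}
\label{l:b}
Suppose $L(s,V)$ has no pole with $s\ge1$. Put $\langle a\rangle=\frac12(\lfloor a\rfloor+\lceil a\rceil)$. Then
\begin{equation}
\label{e:b}
b(V)=\tfrac12\sum\langle|a|\rangle-\tfrac14\tr\bigl(y\,|\,V^{y^2}\bigr),
\end{equation}
where $a$ runs over the eigenvalues of $\lambda$. In particular $b(V)$ depends only on $y$ and the eigenvalues of $\lambda$.
\end{lemma}

\begin{proof}
Both sides are additive, and $V\oplus V\simeq V\oplus V^*$. So we may take $V=U\oplus U^*$, with $U$ irreducible and $\nu\ge0$ on $U$. There are three cases.
$$
\begin{array}{llcl}
U&\text{no pole with }s\ge1&e(V)&o(V)=1\text{ when}\\[2pt]
\dim U=2,\ \lambda=\nu\pm\frac k2&\nu<\frac k2+1&k&\nu>\frac k2\\[2pt]
|\cdot|^\nu&\nu<1&-\frac12&\nu>0\\[2pt]
\sgn|\cdot|^\nu&\nu<2&\frac12&\nu>1
\end{array}
$$
Otherwise $o(V)=0$. In the first case the right side of \eqref{e:b} is $\langle\frac k2+\nu\rangle+\langle|\frac k2-\nu|\rangle$. This is $k$ for $\nu\le\frac k2$, and $k+1$ beyond. In the second it is $-\frac12$ at $\nu=0$, and $\frac12$ beyond. In the third it is $\frac12$ for $0\le\nu\le1$, and $\frac32$ beyond.
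\end{proof}

\section{Real Structures}
\label{s:real}

Fix a maximal compact subgroup of $\LG$, and let $\kappa$ be the antiholomorphic involution fixing it. For $GL(n)$ this is $g\mapsto{}^t\overline g\inv$, the Hermitian dual. Form the semidirect product
$$
\wt G=\ch G\rtimes\Z/4\Z,
$$
in which the generator, also written $\kappa$, acts by this involution. (We use $\Z/4\Z$ because $\iota$ may be nontrivial on $-1\in W_\R$.) The group $\wt G$ acts on $\LG$. The elements of $\ch G\kappa$ are said to have {\em degree one}, and the $\ch G$-conjugates of $\kappa$ are called {\em compact}.

Every compact subgroup of $\LG$ is fixed pointwise by some compact element $\kappa'$. By the Cartan decomposition,
\begin{equation}
\label{e:cartan}
\text{any other is $\exp(X)\kappa'$, where $X\in\ch\g$ centralizes the subgroup.}
\end{equation}

Let $\wt G$ act on parameters, with $\ch G$ acting by conjugation and
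$$
\sigma\star\phi=\sigma\circ\phi\circ\iNT(i)\qquad(\sigma\text{ of degree one}).
$$
The automorphism $\iNT(i)$ of $W_\R$ fixes $\C^*$ and inverts $j$. It is inserted so that the action passes to flats. Indeed \eqref{e:phi} gives
\begin{equation}
\label{e:star}
\sigma\star(y,\Lambda)=\bigl(\sigma(y)\inv,\ \sigma(y\Lambda)\bigr).
\end{equation}

Let $\wt A_\phi$ be the component group of the stabilizer of $\phi$ in $\wt G$. This stabilizer is the same for all $\phi_t$ with $t>0$. As before $\wt A_\phi$ embeds in $\wt A_{\phi_0}$. Choose a compact element $\kappa'$ fixing $\phi_0(W_\R)$, and put
\begin{equation}
\label{e:c}
c_\phi=\phi(i)\kappa'\in\wt A_{\phi_0}.
\end{equation}
By \eqref{e:cartan} this class is well defined. It has order four. It commutes with $A_{\phi_0}$, since the fixed points of $\kappa'$ meet every component of the centralizer of $\phi_0$. Hence
$$
\wt A_{\phi_0}=A_{\phi_0}\times\langle c_\phi\rangle .
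$$
So $\wt A_\phi$ is abelian. It contains $c_\phi^2=\phi(-1)\kappa^2$, but usually not $c_\phi$. The rest of this section produces elements of degree one in $\wt A_\phi$.

\medskip

Let $y\in\LG\setminus\ch G$ lie in a compact subgroup. Let $S\subset\ch G$ be a Cartan subgroup on which $y$ acts by an involution. Write $\s$ for its Lie algebra, and $\s_\R=X_*(S)\otimes\R$. Below, roots and coroots are those of $S$ in $\ch G$. Following the terminology for $G$, a root $\alpha$ is {\em real} if $y\alpha=\alpha$, {\em imaginary} if $y\alpha=-\alpha$, and {\em complex} otherwise.

Let $M$ be the centralizer of $\s^{-y}$, and $M_d$ its derived group. The roots of $M$ are the real roots. By our assumption on the inner class, $-y$ is in the Weyl group. It fixes $\s^{-y}$, so it is in the Weyl group of $M$. Therefore the Weyl group of $M_d$ contains $-1$, and
$$
S\cap M_d=(S^y)^0 .
$$

Let $\Psi$ be a positive system of imaginary roots. Choose $v\in\s_\R^{-y}$, positive on $\Psi$ and killed only by the real roots. Let $\rho_v\in\s_\R^{-y}$ be the half sum of the coroots of the roots positive on $v$. Changing $v$ changes $\rho_v$ by terms $\ch\beta-y\ch\beta$, and
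$$
\exp\bigl(\pi i(\ch\beta-y\ch\beta)\bigr)=\exp\bigl(\pi i(\ch\beta+y\ch\beta)\bigr)\in(S^y)^0 .
$$
Let $\kappa_S$ be a compact element fixing $y$ and the maximal compact subgroup of $S$. It acts by $-1$ on $\s_\R$. By \eqref{e:cartan} it is unique up to $(S^y)^0$. So the next definition does not depend on $v$ or $\kappa_S$.

\begin{definition}
\label{d:adapted}
An element $\sigma\in\wt G$ is {\em adapted to $(y,S,\Psi)$} if
\begin{enumerate}
\item[(a)] $\sigma(y)=y\inv$,
\item[(b)] $\sigma(\mu)=y\mu$ for all $\mu\in\s_\R$,
\item[(c)] $\sigma\in M_d\exp(-\pi i\rho_v)\kappa_S$.
\end{enumerate}
\end{definition}

Two adapted elements differ by an element of $S\cap M_d=(S^y)^0$. By (a) and (b), an adapted element fixes every parameter $(y,\lambda)$ with $\lambda\in\s_\R$. By (b) it inverts the maximal compact subgroup of $(S^y)^0$. Thus
\begin{equation}
\label{e:changey}
\text{$y$ and $\exp(i\mu)y$ have the same adapted elements, for $\mu\in\s_\R^y$.}
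\end{equation}

We need to know how adapted elements behave under Cayley transforms. This rests on a parity statement, similar to those in \cite{ic4}.

\begin{lemma}
\label{l:eight}
Let $\alpha$ be a root in a reduced root system whose Weyl group contains $-1$. The number of roots $\beta$ with $\langle\alpha,\ch\beta\rangle$ and $\langle\beta,\ch\alpha\rangle$ both odd is divisible by $8$.
\end{lemma}

\begin{proof}
We may assume the system is irreducible. In $G_2$ the number is $8$. Otherwise we are counting the roots of the same length as $\alpha$ at an angle of $\pi/3$ or $2\pi/3$. The roots of that length form a system with components of type $A_1$, $D_n$ ($n\ge3$), $E_7$ or $E_8$. The respective numbers are $0$, $8(n-2)$, $64$ and $112$.
\end{proof}

Suppose $\alpha$ is imaginary. Then $y$ acts by a nontrivial involution on the corresponding $\mathfrak{sl}(2)$. Let $h$ span the fixed line, scaled to have real eigenvalues. The {\em Cayley transform} $S_\alpha$ is the Cartan subgroup with Lie algebra $\ker\alpha\oplus\C h$. Its imaginary roots are those of $S$ orthogonal to $\alpha$. Let $\Psi_\alpha$ consist of those in $\Psi$.

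\begin{lemma}
\label{l:cayley}
If $\alpha$ is simple in $\Psi$, then an element adapted to $(y,S,\Psi)$ is also adapted to $(y,S_\alpha,\Psi_\alpha)$.
\end{lemma}

\begin{proof}
Write $\sigma=n\exp(-\pi i\rho_v)\kappa_S$ with $n\in M_d$. Then $n$ acts on $\s$ by $-y$. The element $\kappa_S$ preserves $\C h$, so $\kappa_S(h)=-h$, and $\kappa_S$ also serves for $S_\alpha$.

For (c), take $v'$ generic in the wall $\alpha=0$ of the cone in $\s_\R^{-y}$ defined by $\Psi$, and take $v$ close to $v'$. Let $M'\supset M$ be the Levi subgroup attached to $S_\alpha$. Then $\rho_v-\rho_{v'}$ lies in the Lie algebra of $M'_d$. This gives (c).

For (b) we need $\sigma(h)=h$. It is enough to show that $n\exp(-\pi i\rho_v)$ acts by $-1$ on a root vector $X_\alpha$. The complex roots fall into quadruples $\{\pm\beta,\pm y\beta\}$. Let $m$ be the number of quadruples with $\langle\alpha,\ch\beta\rangle$ odd. The imaginary roots contribute $1$ to $\langle\alpha,\rho_v\rangle$, and each quadruple contributes $\pm\langle\alpha,\ch\beta\rangle$. So $\exp(-\pi i\rho_v)$ acts on $X_\alpha$ by $(-1)^{1+m}$.

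Let $V$ be the sum of the root spaces with $\beta-y\beta=2\alpha$. This is a representation of $M$, so $n$ has determinant $1$ on it. The element $n^2$ is central in $M_d$ \cite[Lemma 5.4]{av}. The weights of $V$ are congruent to $\alpha$ modulo the root lattice of $M$, and $\alpha$ is trivial on $S\cap M_d$. Hence $n^2=1$ on $V$. Now $n$ preserves $\C X_\alpha$, and interchanges the other root spaces in $V$ in pairs, say $p$ of them. Therefore $n$ acts on $X_\alpha$ by $(-1)^p$.

It remains to see that $m\equiv p\pmod 2$. Let $\Delta$ be the set of roots fixed by $s_\alpha y$. This is the root system of $M'_d$, so its Weyl group contains $-1$. The reflection $s_\alpha$ permutes the quadruples counted by $m$. It fixes one precisely when $s_\alpha\beta=y\beta$, that is, when $\beta\in\Delta$. So modulo $2$ we need only count quadruples in $\Delta$. Among these, the ones with $\langle\beta,\ch\alpha\rangle$ even, hence equal to $\pm2$, correspond to the $p$ pairs above. The others are even in number, by Lemma \ref{l:eight}.
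\end{proof}

\begin{lemma}
\label{l:exist}
Adapted elements exist for every $(y,S,\Psi)$.
\end{lemma}

\begin{proof}
If $\sigma$ is adapted to $\Psi$, and $v'$ belongs to another system $\Psi'$, then $\exp(\pi i(\rho_v-\rho_{v'}))$ lies in $S^y$. Its product with $\sigma$ is adapted to $\Psi'$. So one $\Psi$ is enough. We use induction on $\dim\s^y$.

If $y$ inverts $S$, then $y^2=\exp(2\pi i\rho_v)$, and $\exp(-\pi i\rho_v)\kappa_S$ is adapted. Otherwise there is a real root. By \eqref{e:changey} we may assume $y$ acts by $-1$ on its root space. Then $S$ is the Cayley transform $S'_\alpha$ of a Cartan subgroup $S'$ with smaller fixed space. Choose a positive system for $S'$ in which $\alpha$ is simple, and apply Lemma \ref{l:cayley}.
\end{proof}

\section{The Flag Variety}
\label{s:flag}

Fix $\phi$, and use the notation of \eqref{e:P}. Let $\wt K\subset\wt G$ be the stabilizer of $\{y\}\times\caP$ for the action \eqref{e:star}. Then $\wt K\cap\ch G=\ch K$. Let $\caB$ be the variety of Borel subgroups of $\ch E$. The group $\wt K$ acts on $\caB$, an element $\sigma$ of degree one acting by $B'\mapsto\sigma(yB'y\inv)$. This map is antiholomorphic. The projection $\caB\to\caP$ is equivariant.

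Each $B'\in\caB$ contains a $y$-stable Cartan subgroup $S$, unique up to conjugation by a connected subgroup of $\ch K\cap B'$. The imaginary roots of $S$ are roots of $\ch E$, so $B'$ determines a positive system $\Psi$. An element adapted to $(y,S,\Psi)$ lies in $\wt K$. It fixes every Borel subgroup of $\ch E$ containing $S$. In this way we get a well defined class
$$
\epsilon_{B'}\in\pi_0(\Stab_{\wt K}B'),
$$
compatible with conjugation by $\ch K$.

It follows that $\wt K$ preserves each $\ch K$-orbit, and each projection $\pi_\alpha\colon\caB\to\caB_\alpha$ attached to a simple root of $\ch E$. Also, $\pi_0(\Stab_{\ch K}B')=\pi_0(S^y)$ is represented by elements of order at most two in $S^y$, and adapted elements fix these. So every irreducible $\ch K$-equivariant local system on an orbit has a $\wt K$-equivariant structure, unique up to a character of $\Z/4\Z$.

\begin{lemma}
\label{l:line}
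Let $F\simeq\mathbb P^1$ be a fiber of $\pi_\alpha$. The classes $\epsilon_{B'}$, for $B'\in F$, all have the same image $\epsilon_F$ in $\pi_0(\Stab_{\wt K}F)$.
\end{lemma}

\begin{proof}
The image is constant along each orbit of $(\Stab_{\ch K}F)^0$. Choose $B'$ in the open orbit, with $S$ and $\Psi$ as above. The possibilities are well known \cite{lv}. If $\alpha$ is real there is only one orbit. If $\alpha$ is complex the other orbit is the point $s_\alpha B'$, which has the same $S$ and $\Psi$. If $\alpha$ is imaginary, it is simple in $\Psi$. There are then two other orbits, both points, and both give the pair $(S_\alpha,\Psi_\alpha)$. Lemma \ref{l:cayley} applies.
\end{proof}

Any two points in the fiber of $\caB\to\caP$ over $\Lambda$ are joined by a chain of such lines in that fiber. So the classes $\epsilon_{B'}$ over $\Lambda$ have a common image
$$
\epsilon_\phi\in\pi_0(\Stab_{\wt K}\Lambda)=\wt A_\phi .
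$$

\begin{lemma}
\label{l:epsilon}
Let $S$ be any $y$-stable Cartan subgroup containing $\phi(\C^*)$, and suppose $\lambda$ is weakly dominant for $\Psi$. Then every element adapted to $(y,S,\Psi)$ represents $\epsilon_{\phi_t}$ for all $t\ge0$. In particular $\epsilon_\phi=\epsilon_{\phi_0}$ in $\wt A_{\phi_0}$.
\end{lemma}

\begin{proof}
A small regular perturbation of $\lambda$, dominant for $\Psi$, defines a point of $\caB$ over $\Lambda$ with the given $S$ and $\Psi$. This proves the claim for $t=1$. Passing to $\phi_t$ multiplies $y$ by $\exp(\pi i(t-1)\nu)$, and does not change $\lambda$ on imaginary roots. Now use \eqref{e:changey}.
\end{proof}

\begin{theorem}
\label{t:conj}
Let $\caL$ be a $\wt K$-equivariant local system of rank one on an orbit in $\caB$ or $\caP$. Suppose $\epsilon$ acts on its stalks by the scalar $\zeta$. Then at every point, $\epsilon$ acts on the stalk of $\caH^{2k}\IC(\caL)$ by $(-1)^k\zeta$.
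\end{theorem}

\begin{proof}
By smooth pullback it is enough to treat $\caB$. The statement is unaffected by twisting with a character of $\Z/4\Z$, so we need only prove it for one equivariant structure on each local system. We use induction on the dimension of the orbit.

One of two things happens \cite{lv}, \cite[Section 8.6]{green}. If $\caL$ has no descent (of complex type, or by a Cayley transform), then the corresponding standard module is irreducible. So $\IC(\caL)$ is the extension by zero, and there is nothing to prove. Otherwise there are a simple root $\alpha$ and a local system $\caL'$ on a smaller orbit, such that $\IC(\caL)$ is a direct summand of
$$
\mathcal F=\pi_\alpha^*\pi_{\alpha*}\IC(\caL').
$$
Give $\caL'$ a $\wt K$-equivariant structure, with scalar $\zeta$. We claim that $\epsilon$ acts on the stalks of $\caH^{2k}\mathcal F$ by $(-1)^k\zeta$.

At a point of the fiber $F$ this stalk is $H^{2k}(F,\IC(\caL'))$, and the action is that of $\epsilon_F$. The odd cohomology sheaves of $\IC(\caL')$ vanish. So this group is filtered by subquotients of
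$$
H^0_c\bigl(Z,\caH^{2k}\IC(\caL')\bigr)\quad\text{and}\quad H^2_c\bigl(Z,\caH^{2k-2}\IC(\caL')\bigr),
$$
where $Z$ runs over the intersections of $F$ with orbits. Each $Z$ is finite or a connected curve. By Lemma \ref{l:line} we may represent $\epsilon_F$ by $\epsilon_{B'}$, for any $B'\in Z$. A class in $H^0_c$ is determined by its values at the points of $Z$. By induction $\epsilon_F$ therefore acts on $H^0_c$ by $(-1)^k\zeta$. The group $H^2_c$ is a quotient of the stalk at $B'$ tensored with the orientation line. Since $\epsilon_{B'}$ is antiholomorphic it reverses the orientation, and acts by $-(-1)^{k-1}\zeta$. Finally $\epsilon_F$ has finite order, and the claim follows.

The perverse filtration of $\mathcal F$ is $\wt K$-equivariant, as is the isotypic decomposition of each graded piece. The filtration splits by the decomposition theorem \cite{bbd}. So for some equivariant structure on $\caL$, the stalks of $\IC(\caL)$ are equivariant subquotients of those of $\mathcal F$. The claim with $k=0$ shows that this structure has scalar $\zeta$, and the general case is the theorem.
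\end{proof}

\section{Lowest $K$-types}
\label{s:lkt}

In this section $\phi$ is tempered, so $y\lambda=-\lambda$. Choose a $y$-stable Cartan subgroup $S\supset\phi(\C^*)$ with $\dim\s^y$ as small as possible. Then $S^y$ maps onto $A_\phi$. Also $\phi(W_\R)$ centralizes $M_d$, since otherwise an inverse Cayley transform would lower $\dim\s^y$. Choose $v$ as in Section \ref{s:real}, close to $\lambda$. After conjugating we may assume $S=\ch T$ and $v$ is dominant. Then $v$ defines a standard parabolic subalgebra $\mathfrak q=\mathfrak l+\fu$ of $\g$, where $L$ is dual to $M$ and $\rho(\fu)=\rho_v$.

We recall the construction of $J(\phi,\tau)$; see \cite[Chapters 11--14]{abv} and \cite[Chapter 6]{green}. The pullback of $\tau$ to $S^y$ is the restriction of some $\omega\in X^*(\ch T)=X_*(T)$ with $y\omega=-\omega$. Put
\begin{equation}
\label{e:x}
x=\exp\bigl(\pi i(\ch\rho+\omega)\bigr).
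\end{equation}
For this real form $\mathfrak q$ is $\theta$-stable, and $L$ is split modulo its center. The representation $J(\phi,\tau)$ is cohomologically induced from a principal series of $L$ with continuous parameter $0$. That principal series has a one-dimensional lowest $L\cap K$-type, of weight $\lambda-\rho_v$. The lowest $K$-type of $J(\phi,\tau)$ contains the $T$-weight
\begin{equation}
\label{e:lkt}
\lambda-\rho_v+2\rho(\fu\cap\mathfrak p).
\end{equation}
For $\omega=0$ we get a generic representation. Taking it as base point fixes our choice of Whittaker datum.

For $a\in\R$ write $i^a=e^{\pi ia/2}$.

\begin{proposition}
\label{p:lkt}
There is a constant $u_G$ of absolute value $1$, such that for all tempered $(\phi,\tau)$ the element $x$ acts on the lowest $K$-type of $J(\phi,\tau)$ by
$$
u_G\,i^{e(\phi)}\,\tau(\epsilon_\phi c_\phi\inv).
$$
\end{proposition}

\begin{proof}
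The compact roots are trivial on $x$. So by \eqref{e:x} and \eqref{e:lkt} the scalar is
$$
i^{2\langle\lambda,\ch\rho\rangle}\cdot i^{2\langle\rho_v,\ch\rho\rangle}\cdot\tau(z),\qquad z=\exp\bigl(\pi i(\lambda+\rho_v)\bigr).
$$
Here $\lambda+\rho_v$ is a cocharacter of $S$ negated by $y$. Thus $z\in S^y$ and $z^2=1$.

Let $n\in M_d$ represent $-y$. It lies in the identity component of the centralizer of $\phi$. Since $\phi(i)=\exp(\pi i\lambda)$,
$$
n\exp(-\pi i\rho_v)\kappa_S=n\,z\,\phi(i)\kappa_S .
$$
The right side fixes $\phi$, so this element is adapted. Hence $\epsilon_\phi=zc_\phi$.

Since $\lambda$ is dominant, $2\langle\lambda,\ch\rho\rangle$ is the first term of $e(\phi)$. Next,
$$
2\langle\rho_v,\ch\rho\rangle=2\langle\rho,\ch\rho\rangle-2\langle\rho_L,\ch\rho_L\rangle .
$$
The Weyl group of the derived group of $L$ contains $-1$, so its exponents are odd, say $2a_1-1,\dots,2a_l-1$. The sum of the heights of its positive roots is
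$$
2\langle\rho_L,\ch\rho_L\rangle=\sum a_k(2a_k-1)\equiv\sum a_k\pmod4 .
$$
On the other hand $\phi(j)$ fixes the $2\sum(2a_k-1)$ real root vectors, moves the other root spaces, and has trace $2l-\dim T$ on $\s$. So its trace on $\ch\g$ is $4\sum a_k-\dim T$. This proves the formula, with $u_G=i^{2\langle\rho,\ch\rho\rangle-\frac14\dim T}$.
\end{proof}

\section{Hermitian Forms}
\label{s:forms}

We begin with what we need from \cite{altv}. Each $J(\gamma)$ has a c-invariant form which is positive on all its lowest $K$-types. The invariant Hermitian forms are multiples of $\langle x\,\cdot\,,\cdot\rangle^c$ \cite[Sections 10 and 11]{altv}. Suppose the c-invariant form has signature $(p_\mu,q_\mu)$ on the multiplicity space of the $K$-type $\mu$. Put
$$
\Sig J(\gamma)=\sum_\mu\mu(x)(p_\mu-q_\mu)\,\mu ,
$$
where $\mu(x)$ is the scalar by which $x$ acts. Tempered representations are unitary, so Proposition \ref{p:lkt} gives
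\begin{equation}
\label{e:sigtempered}
\Sig J(\phi,\tau)=u_G\,i^{e(\phi)}\tau(\epsilon_\phi c_\phi\inv)\,J(\phi,\tau)|_K\qquad(\phi\text{ tempered}).
\end{equation}

In any bounded interval, $I(\phi_t,\tau)$ is reducible for only finitely many $t>0$. Between these points $\Sig J(\phi_t,\tau)$ is constant. Let $\Sig^+I(\phi,\tau)$ and $\Sig^-I(\phi,\tau)$ be its values just above and just below $t=1$.

\begin{theorem}[{\cite[Theorem 20.6 and Section 21]{altv}}]
\label{t:altv}
\hfil
\begin{enumerate}
\item[(a)] For small $t>0$, $\Sig J(\phi_t,\tau)=\sum\Sig J(\phi_0,\tau_0)$, summed over the extensions $\tau_0$ of $\tau$.
\item[(b)] For $\gamma=(\phi,\tau)$,
$$
\Sig^\pm I(\gamma)=\sum_{\xi=(\psi,\tau')}(\pm1)^{d(\phi)-d(\psi)}\,i^{o(\psi)-o(\phi)}\,Q_{\xi,\gamma}(-1)\,\Sig J(\xi).
$$
\end{enumerate}
\end{theorem}

In stating (b) we have used Proposition \ref{p:KL} and Lemma \ref{l:orientation}. It follows from the theorem and \eqref{e:sigtempered} that all these characters lie in $\caK(G)$.

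\begin{definition}
A {\em Hermitian parameter} is a pair $(\phi,\wt\tau)$, where $\wt\tau$ is a character of $\wt A_\phi$ which is trivial on $c_\phi^2$.
\end{definition}

Such a character takes the values $\pm1$. Each character $\tau$ of $A_\phi$ has two such extensions, which differ by a sign in degree one. Suppose $\tau_0$ extends $\tau$ to $A_{\phi_0}$. Then there is a unique character $\wt\tau_0$ of $\wt A_{\phi_0}$ extending both $\wt\tau$ and $\tau_0$.

For a Hermitian parameter, and for $\sigma\in\wt A_\phi$ of degree one, define
\begin{equation}
\label{e:S}
\begin{aligned}
\Sigma(\phi,\wt\tau)&=u_G\inv\,i^{-e(\phi)}\,\wt\tau(\epsilon_\phi)\Sig J(\phi,\tau),\\
\Sigma^\pm(\phi,\sigma)&=u_G\inv\,i^{-e(\phi)}\sum_\tau\tau(\sigma\epsilon_\phi\inv)\Sig^\pm I(\phi,\tau).
\end{aligned}
\end{equation}
The class $\epsilon_\phi$ is not functorial. The point of the next theorem is that it does not appear there.

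\begin{theorem}
\label{t:forms}
\hfil
\begin{enumerate}
\item[(a)] Let $(\phi,\wt\tau)$ be a Hermitian parameter. There is an invariant Hermitian form on $J(\phi,\tau)$ which, for every $\tau_0$, has sign $\wt\tau_0(c_\phi)$ on the lowest $K$-type of $J(\phi_0,\tau_0)$. Its signature $(P,N)$ satisfies $P-N=\Sigma(\phi,\wt\tau)$.
\item[(b)] The function $t\mapsto\Sigma^+(\phi_t,\sigma)$ on $(0,1]$ is a right continuous step function, with left limits $\Sigma^-(\phi_t,\sigma)$. For small $t$ its value is
$$
\sum_{\tau_0}\tau_0(\sigma c_\phi\inv)\,J(\phi_0,\tau_0)|_K ,
$$
summed over all characters of $A_{\phi_0}$.
\item[(c)] For each $\xi=(\psi,\tau')$ belonging to $\caP$, choose a Hermitian parameter $\wt\xi$ extending it. Then
$$
\Sigma^\pm(\phi,\sigma)=\sum_\xi(\pm1)^{d(\phi)-d(\psi)}\,i^{b(\psi)-b(\phi)}\,\tr\bigl(\sigma\,|\,\caH^*\IC(\wt\xi)_\Lambda\bigr)\,\Sigma(\wt\xi).
$$
Each term is independent of the choice.
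\end{enumerate}
\end{theorem}

\begin{proof}
The character $\Sigma(\phi,\wt\tau)$ is attached to a multiple of $\langle x\,\cdot\,,\cdot\rangle^c$ by a scalar of absolute value $1$. By Proposition \ref{p:lkt} and Lemma \ref{l:epsilon}, the coefficient in it of the lowest $K$-type of $J(\phi_0,\tau_0)$ is
$$
\wt\tau(\epsilon_\phi)\,\tau_0(\epsilon_\phi c_\phi\inv)=\wt\tau_0(c_\phi).
$$
This is real, so the multiple is Hermitian. This proves (a).

Part (b) follows from Theorem \ref{t:altv}(a) and \eqref{e:sigtempered}, since $\epsilon_{\phi_t}$ and $e(\phi_t)$ do not depend on $t$.

For (c), write $\sigma=(\sigma\epsilon_\phi\inv)\epsilon_\phi$. By Theorem \ref{t:conj} and \eqref{e:Q},
$$
\tr\bigl(\sigma\,|\,\caH^*\IC(\wt\xi)_\Lambda\bigr)=\wt\tau'(\epsilon_\psi)\sum_\tau\tau(\sigma\epsilon_\phi\inv)\,Q_{\xi,(\phi,\tau)}(-1).
$$
Now substitute Theorem \ref{t:altv}(b) into \eqref{e:S}, and use $b=e+o$.
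\end{proof}

Ordinary $K$-characters satisfy similar identities. For $a\in A_\phi$ put $C(\phi,a)=\sum_\tau\tau(a)I(\phi,\tau)|_K$. Propositions \ref{p:K} and \ref{p:KL} give
\begin{equation}
\label{e:unsigned}
C(\phi,a)=\sum_{\tau_0}\tau_0(a)\,J(\phi_0,\tau_0)|_K
=\sum_\xi\tr\bigl(a\,|\,\caH^*\IC(\xi)_\Lambda\bigr)\,J(\xi)|_K .
\end{equation}

\section{Functoriality}
\label{s:functoriality}

Let $\iota\colon\ch H\rtimes W_\R\to\LG$ be as in the introduction, with both groups in the compact inner class. Objects for $H$ carry a subscript $H$. On $\C^*$ we have $\iota(z)=(z/\overline z)^\mu$, where $\mu\in\ch\g$ centralizes $\iota(\ch H)$. So $\iota$ preserves real infinitesimal character, and $(\iota\phi)_t=\iota(\phi_t)$. We identify $\ch\h$ with its image, and realize $r$ on the orthogonal complement $\fr$. Then
\begin{equation}
\label{e:Ad}
\Ad\circ\iota\phi=(\Ad\circ\phi)\oplus(r\circ\phi),
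\end{equation}
and $r\circ\phi$ is self-dual. Call $\phi$ {\em small} if it satisfies \eqref{e:nopole}. The table in the proof of Lemma \ref{l:b} shows that $\phi_t$ is then small for $0\le t\le1$.

\begin{lemma}
\label{l:extend}
After conjugating $\iota$, its restriction to $\ch H$ extends to a homomorphism $\iota\colon\wt H\to\wt G$, preserving degrees, such that
$$
\iota(\sigma\star\phi)=\iota(\sigma)\star\iota\phi,\qquad \iota(c_\phi)=c_{\iota\phi}.
$$
\end{lemma}

\begin{proof}
Choose $\kappa_H$ commuting with the Galois action on $\ch H$. Its fixed points in $\ch H$, together with $W_\R$, have compact image in $\LG$. So we may assume $\kappa$ fixes this image. Let $u$ be the image of $i\in W_\R$, and set $\iota(\kappa_H)=u\kappa$. Since $u$ centralizes $\iota(\ch H)$ and $u^4=1$, this defines a homomorphism.

From the definitions, $\kappa\star\iota\phi$ is the conjugate of $\iota(\kappa_H\star\phi)$ by $u$. Since $u^2$ centralizes $\iota(\ch H\rtimes W_\R)$, the first formula follows. The second follows from \eqref{e:c}, because $(\iota\phi)(i)=\iota(\phi(i))u$.
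\end{proof}

Thus we have maps $\wt A_\phi\to\wt A_{\iota\phi}$, and Hermitian parameters pull back to Hermitian parameters. We also have a $\wt K_H$-equivariant map
$$
f\colon\caP_H\to\caP ,
$$
which takes the flat through $\lambda$ to the flat through $\lambda+\mu$.

\begin{lemma}
\label{l:transverse}
The small parameters form an open subset $\caU$ of $\caP_H$.
\begin{enumerate}
\item[(a)] For $\psi$ in $\caU$ we have $d(\iota\psi)=d(\psi)$, and $b(\iota\psi)-b(\psi)$ is independent of $\psi$.
\item[(b)] For a Hermitian parameter $(\psi',\wt\tau')$ belonging to $\caP$,
$$
f^*\IC(\psi',\wt\tau')|_\caU\simeq\bigoplus_\psi\IC(\psi,\wt\tau'\circ\iota)|_\caU ,
$$
equivariantly for $\wt K_H$. The sum is over the orbits $\psi$ in $\caU$ with $\iota\psi$ conjugate to $\psi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\caP_H$ the operator $y$ on $\fr$ is fixed, and the subspaces $\fr_{\ge a}$ vary algebraically. By Lemma \ref{l:pole} the order of the pole at $a$ is upper semicontinuous. There are finitely many orbits, so $\caU$ is open.

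By \eqref{e:Ad}, $b(\iota\psi)-b(\psi)=b(r\circ\psi)$. This is constant on $\caU$ by Lemma \ref{l:b}.

The conormal space to a $\ch K$-orbit in $\caP$ is
$$
\{X\in\ch\g_{\ge1}\mid yX=-X\}.
$$
(Its dimension is the order of the pole of the adjoint L-factor at $1$; compare \cite{cdfz}.) At $\iota\psi$ it is the direct sum of the same space for $H$ and a subspace of $\fr$. For $\psi$ in $\caU$ the latter is zero, by Lemma \ref{l:pole}. The codifferential of $f$ is the projection to $\ch\h$, so it is an isomorphism on conormal spaces. This completes (a).

It also shows that $\ch K\times\caU\to\caP$ is smooth, and that the preimage of an orbit in $\caU$ is a disjoint union of open and closed $\ch K_H$-orbits. Smooth pullback commutes with intermediate extension, which gives (b).
\end{proof}

Define $\iota_K\colon\caK(H)\to\caK(G)$ by $\iota_K(\pi|_K)=(\iota_*\pi)|_K$ for tempered $\pi$. The following statement contains Theorems \ref{t:main} and \ref{t:signature}.

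\begin{theorem}
\label{t:main2}
Let $(\phi,\wt\tau)$ be a Hermitian parameter for $H$, with $\phi$ small. Then:

\medskip
\noindent{\rm(a)} $\displaystyle\sum_{\wt\tau'\circ\iota=\wt\tau}\Sigma(\iota\phi,\wt\tau')=\iota_K\,\Sigma_H(\phi,\wt\tau)$;

\smallskip
\noindent{\rm(b)} $\displaystyle\sum_{\tau'\circ\iota=\tau}J(\iota\phi,\tau')|_K=\iota_K\bigl(J_H(\phi,\tau)|_K\bigr)$.

\medskip
\noindent Consequently, if the form attached to $\wt\tau$ has signature $(P,N)$, then the sum of the forms attached to the $\wt\tau'$ has signature $(\iota_KP,\iota_KN)$.
\end{theorem}

\begin{proof}
Let $D(\phi,\wt\tau)$ be the left side of (a) minus the right side. For $\sigma\in\wt A_\phi$ of degree one put
$$
D^\pm(\phi,\sigma)=\Sigma^\pm(\iota\phi,\iota(\sigma))-\iota_K\,\Sigma_H^\pm(\phi,\sigma).
$$
Apply Theorem \ref{t:forms}(c) to $G$, and compute the stalks by Lemma \ref{l:transverse}(b). We get a sum over orbits $\psi$ in $\caU$ and characters of $A_{\iota\psi}$. Group the characters by their pullback to $A_\psi$. In each group, choose the Hermitian extensions so that they also have a common pullback. By Lemma \ref{l:transverse}(a) the factors involving $d$ and $b$ agree with those for $H$. Subtracting Theorem \ref{t:forms}(c) for $H$ gives
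\begin{equation}
\label{e:D}
D^\pm(\phi,\sigma)=\sum_\xi(\pm1)^{d(\phi)-d(\psi)}\,i^{b(\psi)-b(\phi)}\,\tr\bigl(\sigma\,|\,\caH^*\IC(\wt\xi)_\Lambda\bigr)\,D(\wt\xi).
\end{equation}
The sum is over parameters for $H$. Only small ones contribute, because $\caU$ is open.

Fix $R$, and consider small parameters with $\|\lambda\|\le R$. Since $2\lambda_0$ is a cocharacter, $\|\lambda_0\|$ takes only finitely many values. We prove $D=0$ by downward induction on $\|\lambda_0\|$.

Apply \eqref{e:D} to $\phi_t$, for $0<t\le1$. By the remark after Proposition \ref{p:KL} and the inductive hypothesis, only the terms with $\psi=\phi_t$ survive. Thus
\begin{equation}
\label{e:Dt}
D^+(\phi_t,\sigma)=D^-(\phi_t,\sigma)=\sum_\tau\wt\tau(\sigma)\,D(\phi_t,\wt\tau).
\end{equation}
So by Theorem \ref{t:forms}(b), $D^+(\phi_t,\sigma)$ is constant in $t$. Put $a=\sigma c_\phi\inv\in A_{\phi_0}$. By Lemma \ref{l:extend}, $\iota(\sigma)c_{\iota\phi}\inv=\iota(a)$. Hence the value for small $t$ is
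$$
\sum_{\tau_0'}\tau_0'(\iota(a))\,J(\iota\phi_0,\tau_0')|_K-\iota_K\sum_{\tau_0}\tau_0(a)\,J_H(\phi_0,\tau_0)|_K .
$$
This is zero by the definition of $\iota_K$. So \eqref{e:Dt} vanishes at $t=1$, for all $\sigma$ in a coset of $A_\phi$. Fourier inversion gives $D(\phi,\wt\tau)=0$, proving (a).

For (b), the first equality in \eqref{e:unsigned} shows $C(\iota\phi,\iota(a))=\iota_KC_H(\phi,a)$. Let $D'$ be the difference of the two sides of (b). The second equality in \eqref{e:unsigned} and Lemma \ref{l:transverse}(b) then give
$$
\sum_\xi\tr\bigl(a\,|\,\caH^*\IC(\xi)_\Lambda\bigr)D'(\xi)=0\qquad(a\in A_\phi).
$$
Downward induction on $\|\lambda_0\|$ and Fourier inversion show $D'=0$.

Finally, each $\tau'$ with $\tau'\circ\iota=\tau$ has exactly one Hermitian extension pulling back to $\wt\tau$. So the forms attached to the $\wt\tau'$ add up to a nondegenerate form on $\iota_*J_H(\phi,\tau)$. Let $(P',N')$ be its signature. By Theorem \ref{t:forms}(a), parts (a) and (b) say $P'\mp N'=\iota_K(P\mp N)$.
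\end{proof}

\section{Examples}
\label{s:examples}

Condition \eqref{e:nopole} holds whenever the eigenvalues of $\nu$ on $\ch\g/\ch\h$ are less than $1$. This already covers inclusions such as $G_2\times F_4\subset E_8$, which are not endoscopic. The table in Section \ref{s:lfactors} shows that the discrete part of $\phi$ can only enlarge the allowed range. Here are two cases in which it does.

First let $\mathfrak l+\fu$ be a standard parabolic subalgebra of $\g$, and take $H=L$ in its compact inner class. The inclusion $\ch L\subset\ch G$ extends to an L-homomorphism $\iota$, with $\iota(z)=(z/\overline z)^{\rho(\fu)}$. The element $\iota(j)$ interchanges $\ch\fu$ and its opposite \cite[Section 5]{arthur}. In the good range $\iota_*$ is cohomological induction.

\begin{corollary}
\label{c:levi}
Let $\pi=J_L(\phi,\tau)$ be unitary. Suppose the infinitesimal character $\lambda$ of $\iota\phi$ has all its eigenvalues on $\ch\fu$ greater than $-1$. Then $\iota_*\pi$ is unitary or zero.
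\end{corollary}

\begin{proof}
The eigenvalues of $\lambda$ on the opposite nilradical are less than $1$, so $\fr_{\ge1}\subset\ch\fu$. This space contains no eigenvector of $y$. By Lemma \ref{l:pole}, $\phi$ is small.
\end{proof}

Next let $G(\R)$ be split of type $G_2$, $F_4$ or $E_8$. A minimal principal series is given by an element $\delta\in\ch T$ with $\delta^2=1$, and a continuous parameter $\nu$, which we take to be real. A root $\alpha$ of $\ch G$ is {\em good} if $\alpha(\delta)=1$. Let $H$ be the split group dual to $\Cent_{\ch G}(\delta)$.

\begin{corollary}
\label{c:good}
Suppose the spherical representation of $H(\R)$ with parameter $\nu$ is unitary, and $|\alpha(\nu)|<2$ for every root which is not good. Then the Langlands subquotients of the principal series $(\delta,\nu)$ of $G(\R)$ are unitary.
\end{corollary}

\begin{proof}
For $\delta\ne1$ the type of $\ch H$ is $A_1A_1$; $B_4$ or $C_3A_1$; $D_8$ or $E_7A_1$, respectively. In each case the Weyl group contains $-1$, so $H(\R)$ has a compact Cartan subgroup. Let $\iota$ be trivial on $\C^*$, with $\iota(j)=\delta\times j$, and let $\phi(w)=|w|^\nu$. Then $\iota\phi$ is the parameter of the principal series, and $A_\phi=1$. The representation $r\circ\phi$ is the sum of the characters $\sgn|\cdot|^{\alpha(\nu)}$, over the roots which are not good. So $\phi$ is small.
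\end{proof}

The spherical unitary duals of the split classical groups are known \cite{barbasch}. The corollary therefore produces explicit families of nonspherical unitary representations of $F_4$ and $E_8$.

\begin{remark}
The converse of Theorem \ref{t:main} is false, because $\iota_K$ has a kernel. Take $L=U(1,1)\times U(1)$ in $U(2,1)$. The spherical complementary series of $U(2,1)$ is the transfer of a principal series of $L$ with two lowest $K$-types of opposite sign. Theorem \ref{t:signature} gives the correct statement: if $\phi$ is small and $\iota_*\pi$ is irreducible, then $\iota_*\pi$ is unitary if and only if $\iota_KP=0$ or $\iota_KN=0$.
\end{remark}

\end{document}
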